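\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremp}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\title{\bf Optimal volume bounds in quantitative Helly theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to absolute constants, the loss in volume radius in Helly's theorem when subfamilies of size $n$ are checked, for every $n\ge 2d$. In particular, if any $2d$ members of a finite family of convex sets in $\R^d$ have an intersection of volume at least one, then the whole family has an intersection of volume at least $(Cd)^{-d/2}$, and this exponent is best possible. The same bounds hold in the colorful setting once there are at least $3d$ colors. With only $2d$ colors we obtain $(Cd)^{-3d/2}$. We also give an exact colorful Steinitz theorem for volume.
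\end{abstract}

\section{Introduction}

The theorems of Helly and Carath\'eodory describe a convex set by means of a few of the half-spaces or points that define it. Their quantitative versions ask how much of its volume such a description can capture. De Loera, La Haye, Rolnick, and Sober\'on \cite{DLRS} showed that the loss can be made arbitrarily small, also in the colorful setting, by allowing more half-spaces or points.

This paper finds the correct relation between the number of sets and the loss of volume. Table~\ref{table} compares our bounds with the best earlier ones known to us. Throughout, $d\ge2$, $B$ is the Euclidean unit ball of $\R^d$, and $\kappa_d=\vol(B)$. The letters $c$ and $C$ denote positive absolute constants, which may change from one occurrence to the next.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|}
\hline & Earlier bound & This paper\\
\hline Volume, $2d$ sets checked & $(Cd)^{-3d/2}$ \cite{Bra} & $(Cd)^{-d/2}$ $\star$ (\ref{main}, \ref{mono})\\
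\hline Volume, $2d$ of $3d$ colors checked & $d^{-O(d^2)}$ \cite{DFN} & $(Cd)^{-d/2}$ $\star$ (\ref{main})\\
\hline Volume, $2d$ colors & $d^{-O(d^2)}$ \cite{Iva} & $(Cd)^{-3d/2}$ (\ref{twod})\\
\hline Sets needed for loss $\ep$ & $d(Cd^2/\ep)^{(d-1)/2}$ \cite{DLRS} & $(Cd/\ep)^{(d-1)/2}$ $\star$ (\ref{cor})\\
\hline Colors needed for loss $\ep$ & $O_d(\ep^{-(d^2-1)/4})$ \cite{RS} & $(Cd/\ep)^{(d-1)/2}$ $\star$ (\ref{cor})\\
\hline
\end{tabular}
\caption{\emph{Helly-type theorems for volume.} A star marks a bound that is optimal up to the value of $C$. Numbers in parentheses refer to the statements below.}\label{table}
\end{table}

We start from the following two classical results. All families in this paper are finite and non-empty.

\begin{theoremp}[Helly]
If any $d+1$ or fewer members of a family of convex sets in $\R^d$ have a common point, then all its members do.
\end{theoremp}

\begin{theoremp}[B\'ar\'any, 1982 {\cite[Theorem 2.3]{Bar}}]
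If $p\in\conv X_i$ for sets $X_1,\ldots,X_d\subset\R^d$, then $p\in\conv\{0,x_1,\ldots,x_d\}$ for some $x_1\in X_1,\ldots,x_d\in X_d$.
\end{theoremp}

When several sets or families are given, we call them \emph{colors}. A choice of elements is \emph{colorful} if no two of them come from the same color.

The rest of the introduction reviews earlier work and describes our results. Section~\ref{sec-car} contains the Carath\'eodory-type result, Section~\ref{sec-helly} the main Helly-type theorem, and Section~\ref{sec-twod} the results specific to $2d$ sets or colors. Standard facts about convex bodies can be found in \cite{Sch}.

\subsection*{Carath\'eodory-type contributions}

Let $n(d,\ep)$ be the least $m$ such that every convex set of volume one in $\R^d$ contains a polytope with at most $m$ vertices and volume at least $1-\ep$.

\begin{theoremp}[De Loera, La Haye, Rolnick, Sober\'on {\cite[Theorem 2.4]{DLRS}}]
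Let $m=d\cdot n(d,\ep)$. If the convex hulls of $X_1,\ldots,X_m\subset\R^d$ contain a common convex set of volume one, then some colorful choice has a convex hull of volume at least $1-\ep$. At least $n(d,\ep)$ colors are necessary.
\end{theoremp}

In Section~\ref{sec-car} we observe that the factor $d$ can be removed. For compact sets the common convex set is not needed either, and Theorem~\ref{steinitz} gives the exact answer for every number of colors. This is a short application of classical symmetrization.

\subsection*{Helly-type contributions}

Suppose that any $2d$ members of a family of convex sets in $\R^d$ have an intersection of volume at least one. B\'ar\'any, Katchalski, and Pach \cite{BKP} proved that the whole intersection has volume at least $d^{-2d^2}$, and that $2d-1$ sets give no bound at all. Nasz\'odi \cite{Nas} improved the estimate to $(Cd)^{-2d}$ and showed that it cannot exceed $(cd)^{-d/2}$. The record since then has been the following; see also \cite{AAK} and the account in \cite{Iva}.

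\begin{theoremp}[Brazitikos, 2017 \cite{Bra}]
Under the hypothesis above, the whole intersection has volume at least $(Cd)^{-3d/2}$.
\end{theoremp}

Checking larger subfamilies gives more. Brazitikos obtained $(Cd)^{-d}$ from subfamilies of size $Cd$, and Fernandez Vidal, Galicer, and Merzbacher \cite{FGM} gave bounds that improve further with the size. At the other end of the range, \cite[Theorem 3.1]{DLRS} combined with \cite{RSW} shows that subfamilies of size $d(Cd^2/\ep)^{(d-1)/2}$ guarantee volume $(1+\ep)^{-1}$.

In the colorful problem one assumes that the colorful intersections have volume at least one, and looks for a color whose own intersection is large. The first such theorem is \cite[Theorem 3.6]{DLRS}. It has loss $\ep$ and an unspecified number of colors. Rolnick and Sober\'on \cite{RS} gave another proof using floating bodies, which leads to $O(\ep^{-(d^2-1)/4})$ colors for fixed $d$. Sarkar, Xue, and Sober\'on \cite{SXS} proved a version with $d(d+3)/2$ colors. Dam\'asdi, F\"oldv\'ari, and Nasz\'odi \cite{DFN} obtained volume $d^{-O(d^2)}$ with $3d$ colors, checking only colorful choices of $2d$ sets. The smallest possible number of colors was reached recently, in the plane in \cite{BMT} and in general by Ivanov.

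\begin{theoremp}[Ivanov, 2026 \cite{Iva}]
If every colorful intersection from $2d$ families of convex sets in $\R^d$ has volume at least one, then the intersection of one of the families has volume at least $d^{-O(d^2)}$.
\end{theoremp}

Our main result is Theorem~\ref{main}. It says that checking $n\ge2d$ sets guarantees volume
\[
\left(1+\frac{C}{(n/d)^{2/(d-1)}-1}\right)^{-d/2},
\]
and that this is optimal for all $n$ and $d$, up to the value of $C$. For $n=2d$ the bound is $(Cd)^{-d/2}$, which matches Nasz\'odi's example. The theorem holds in the colorful setting with $\max\{n,3d\}$ colors.

The proof starts from a colorful intersection of least volume, as in \cite{DLRS}, and finds a floating body inside one color, as in \cite{RS}. The new step is Lemma~\ref{drop}: a polytope with as few as $3d$ facets has one whose removal adds little volume. Reisner, Sch\"utt, and Werner \cite{RSW} proved a statement of this kind for polytopes with exponentially many facets. Exchanging an unimportant constraint for a central cut is also the idea of Vaidya's cutting plane method \cite{Vai}.

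When the number of colors is at least $2d$ but less than $3d$, we do not obtain the optimal bound. In that range Theorem~\ref{twod} improves Ivanov's estimate to $(Cd)^{-3d/2}$.

\section{Quantitative Carath\'eodory theorems}\label{sec-car}

The one tool we need is the following.

\begin{theoremp}[Rogers and Shephard, 1958 \cite{RSh}]
For $x_1,\ldots,x_m,u\in\R^d$ and real $c_1,\ldots,c_m$, the volume of $\conv\{x_1+sc_1u,\ldots,x_m+sc_mu\}$ is a convex function of $s$.
\end{theoremp}

\begin{theorem}[Exact colorful Steinitz with volume]\label{steinitz}
Let $v(m,d)$ be the largest volume of the convex hull of $m$ points in a Euclidean ball of volume one. If $X_1,\ldots,X_m\subset\R^d$ are compact and $\vol(\conv X_i)\ge1$ for all $i$, then there are $x_1\in X_1,\ldots,x_m\in X_m$ with
\[
\vol(\conv\{x_1,\ldots,x_m\})\ge v(m,d).
\]
This is best possible for all $m$ and $d$.
\end{theorem}

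\begin{proof}
We apply Macbeath's argument \cite{Mac} to several bodies at once, as Paouris and Pivovarov \cite{PP} do for random polytopes. Let $K_i=\conv X_i$, and let $\Phi$ be the largest volume of the convex hull of a colorful choice from $K_1,\ldots,K_m$.

Write $\R^d=\R^{d-1}\times\R$ and take points $(y_i,t_i)$ in the Steiner symmetrals of the $K_i$. Let $c_i$ be the height of the midpoint of the chord of $K_i$ over $y_i$, so that $(y_i,c_i\pm t_i)\in K_i$. The volume of the convex hull of the points $(y_i,t_i+sc_i)$ is at most $\Phi$ for $s=1$ and, after a reflection, for $s=-1$. By convexity it is at most $\Phi$ for $s=0$. Thus simultaneous symmetrization does not increase $\Phi$. Repeated symmetrizations bring all the $K_i$ arbitrarily close to concentric balls, so $\Phi\ge v(m,d)$.

The theorem of Rogers and Shephard also shows that the volume of the convex hull is convex in each point separately. We can therefore replace the points of $K_i$ by points of $X_i$, one color at a time, without decreasing the volume. Equal balls show that the bound is attained.
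\end{proof}

The last step works for arbitrary sets $X_i$. Applied to the vertices of a polytope inside a common convex set, it shows that $m=n(d,\ep)$ colors suffice in \cite[Theorem 2.4]{DLRS}.

\section{Quantitative Helly theorems}\label{sec-helly}

The whole range of parameters is governed by one quantity.

\begin{definition}
For $n>d$ we put
\[
q=\left(\frac dn\right)^{2/(d-1)}\qquad\text{and}\qquad \Lambda(n,d)=\frac{q}{1-q}.
\]
\end{definition}

Up to absolute constants, $\Lambda(n,d)$ is $d/\ln(n/d)$ for $2d\le n\le e^d$, and $n^{-2/(d-1)}$ for $n\ge e^d$.

\begin{theorem}[Optimal quantitative Helly with volume]\label{main}
Let $n\ge2d$ and $N=\max\{n,3d\}$. Let $\ff_1,\ldots,\ff_N$ be families of convex sets in $\R^d$ such that every colorful choice of $n$ sets has an intersection of volume at least one. Then, for some $i$,
\[
\vol\left(\bigcap\ff_i\right)\ge\bigl(1+C\Lambda(n,d)\bigr)^{-d/2}.
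\]
Moreover, there are examples with $\ff_1=\cdots=\ff_N$ in which this volume is at most $(1+c\Lambda(n,d))^{-d/2}$.
\end{theorem}

Taking equal families gives the monochromatic theorem for every $n\ge2d$. For small losses we get the following form of Theorems 3.1 and 3.6 of \cite{DLRS}.

\begin{corollary}\label{cor}
Let $0<\ep\le1$. The least size of the subfamilies that must be checked to guarantee volume $(1+\ep)^{-1}$ lies between $(cd/\ep)^{(d-1)/2}$ and $(Cd/\ep)^{(d-1)/2}$. So does the least number of colors that guarantees this volume in the colorful problem.
\end{corollary}

We first pass to half-spaces. Call $\ff_1,\ldots,\ff_N$ \emph{reduced} if each $\ff_i$ consists of the facet half-spaces of a full-dimensional polytope $K_i$, and any $d$ of these half-spaces, from the same or different colors, have linearly independent normals.

\begin{lemma}\label{reduce}
Let $N\ge n$ and $v>0$. Consider the statement that, for $N$ families of convex sets whose colorful $n$-fold intersections have volume at least one, some family has an intersection of volume at least $v$. If it holds for reduced families, it holds in general.
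\end{lemma}

\begin{proof}
We may assume that every $\bigcap\ff_i$ has finite volume. Let $0<\eta<1$. In each colorful $n$-fold intersection fix a polytope of volume at least $1-\eta$. Replace each $F\in\ff_i$ by the convex hull $F'\subset F$ of the polytopes fixed for the choices in which $F$ represents color $i$.

Now take as color $i$ all facet half-spaces of the polytopes $F'$ with $F\in\ff_i$. Colorful $n$-fold intersections have volume at least $1-\eta$, and the intersection of color $i$ is a bounded subset of $\bigcap\ff_i$. Move all half-spaces of color $i$ outward by a common positive distance, chosen so that their intersection has volume $\vol(\bigcap\ff_i)+\eta/2$.

After a small generic perturbation the normals are in general position, each half-space still contains its polytope $F'$, and the intersection of color $i$ has positive volume at most $\vol(\bigcap\ff_i)+\eta$. Discarding redundant half-spaces gives reduced families. By scaling, $\vol(\bigcap\ff_i)+\eta\ge(1-\eta)v$ for some $i$. Let $\eta\to0$.
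\end{proof}

The next lemma is the core of the proof.

\begin{lemma}[Dropping a half-space]\label{drop}
Let $P=H_1\cap\cdots\cap H_n$ be a full-dimensional polytope given by $n>2d$ closed half-spaces. Put $P_j=\bigcap_{l\ne j}H_l$ and
\[
\delta=\min_j\left(1-\frac{\vol(P)}{\vol(P_j)}\right).
\]
Then
\begin{enumerate}
\item[(a)] $\delta\le2d/n$;
\item[(b)] $\delta\le0.36$ if $n\ge3d$;
\item[(c)] $\delta\le32d(d+2)^2q^{(d+1)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $H_j$ is redundant, then $\delta=0$. So assume that the $H_j$ define distinct facets $F_j$, and write $V=\vol(P)$.

Let $\ell_j$ be the distance from the centroid of $P$ to $\partial H_j$. Since $\sum_j\ell_j\vol_{d-1}(F_j)=dV$, we can fix $j$ with $\ell_j\vol_{d-1}(F_j)\le dV/n$. Let $\phi(t)$ be the $(d-1)$-volume of the section of $P_j$ at signed distance $t$ from $\partial H_j$, where $t>0$ inside $H_j$. These sections are bounded because $P$ is, and $\phi$ is log-concave by Brunn's theorem. We have
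\[
\phi(0)=\vol_{d-1}(F_j),\qquad\int_0^\infty\phi=V,\qquad\int_0^\infty t\phi(t)\,dt=\ell_jV.
\]
Put $R=\int_{-\infty}^0\phi=\vol(P_j\setminus P)$, which for now may be infinite. Take any finite $R_0$ with $0<R_0\le R$, and let $\rho=R_0/\phi(0)$. Then
\[
\phi(t)\le\phi(0)e^{t/\rho}\qquad\text{for all }t>0.
\]
Indeed, if this failed at one point, log-concavity would give $\phi(t)<\phi(0)e^{t/\rho}$ for all $t<0$, and hence $R<R_0$.

Among non-negative functions on $[0,\infty)$ with this upper bound and integral $V$, the first moment is least for the one that equals the bound on an interval $[0,\rho L]$ and vanishes afterwards. Here $V=R_0(e^L-1)$, so $e^{-L}=\delta_0:=R_0/(R_0+V)$. That first moment is $\phi(0)\rho^2(Le^L-e^L+1)$. Therefore
\begin{equation}\label{gamma}
\frac dn\ge\frac{\phi(0)}{V^2}\int_0^\infty t\phi(t)\,dt\ge\frac{Le^L-e^L+1}{(e^L-1)^2}=\gamma(\delta_0),
\end{equation}
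where, for $0<x<1$,
\[
\gamma(x)=\frac{x\,(\ln(1/x)-1+x)}{(1-x)^2}=\frac12-\sum_{k\ge1}\frac{(1-x)^k}{(k+1)(k+2)}.
\]
The series shows that $\gamma$ is increasing and that $\gamma(x)\ge x/2$. Thus $\delta_0\le2d/n<1$ for every admissible $R_0$. It follows that $R$ is finite, and we may take $R_0=R$. This proves (a). Since $\gamma(0.36)>0.335>1/3$, it also proves (b).

Part (c) is a form of the result of \cite{RSW}. We prove it by a packing argument in the manner of Dudley \cite{Dud}. Put $h=16(d+2)^2q$ and recall that $d/n=q^{(d-1)/2}$. If $h>1/d$, then (c) follows from (a), so assume $h\le1/d$. By John's theorem we may assume that $B\subset P\subset dB$. Write $H_j=\{x:\langle u_j,x\rangle\le b_j\}$ with $|u_j|=1$ and $b_j\ge1$.

Call $j$ \emph{deep} if $P_j\not\subset(1+h)H_j$. For deep $j$ there is $p_j\in F_j$ with $(1+h)p_j\in P_j$. Choose $t_j\ge1$ so that $y_j=p_j+t_ju_j$ has norm $d+1$. For distinct deep indices $j$ and $l$,
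\[
\langle u_l,p_l-p_j\rangle\ge b_l-\frac{b_l}{1+h}\ge\frac h2,
\]
and consequently
\[
|y_j-y_l|^2\ge4\langle p_j-p_l,\,t_ju_j-t_lu_l\rangle\ge4h.
\]
The open balls of radius $\sqrt h$ around the $y_j$ are thus disjoint. Comparing volumes, the number of deep indices is at most
\[
\frac{(d+1+\sqrt h)^d-(d+1-\sqrt h)^d}{h^{d/2}}\le2d\left(\frac{d+2}{\sqrt h}\right)^{d-1}=\frac{2n}{4^{d-1}}\le\frac n2.
\]
Hence there is an index $j$, not deep, for which $\Delta=\conv(\{0\}\cup F_j)$ has volume at most $2V/n$. The segment from $0$ to any point of $P_j\setminus P$ leaves $P$ through $F_j$, so $P_j\setminus P\subset(1+h)\Delta\setminus\Delta$. We conclude that
\[
\delta\le\bigl((1+h)^d-1\bigr)\frac2n\le\frac{4dh}{n}=64(d+2)^2q^{(d+1)/2}.\qedhere
\]
\end{proof}

Next we bound from below the intersection of half-spaces that each cut little from a convex body. For $0<s<1$, let $r(s)$ be the norm of the centroid of a cap of $B$ of volume $s\kappa_d$. We use Gr\"unbaum's theorem \cite{Gru}: a closed half-space containing the centroid of a convex body contains more than the fraction $1/e$ of its volume.

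\begin{lemma}\label{float}
Let $K$ be a convex body and $0<\delta<1/e$. The intersection of all closed half-spaces $H$ with $\vol(K\setminus H)\le\delta\vol(K)$ has volume at least $r(e\delta)^d\vol(K)$.
\end{lemma}

\begin{proof}
Put $s=e\delta$. Let $M(K)$ be the set of barycenters of the measurable functions $\varphi:K\to[0,1]$ with $\int\varphi=s\vol(K)$. This compact convex set is the Ulam floating body of Huang, Slomka, and Werner \cite{HSW}, who also compared it with the usual floating body.

A linear functional attains its maximum on $M(K)$ at the centroid of the cap of $K$ of volume $s\vol(K)$ in its direction. In particular $M(B)=r(s)B$. Apply this to the outer normal of a half-space $H$ as in the statement. If the centroid of the cap were outside $H$, Gr\"unbaum's theorem would give $\vol(K\setminus H)>s\vol(K)/e=\delta\vol(K)$. Hence $M(K)\subset H$.

It remains to show that $\vol(M(K))\ge r(s)^d\vol(K)$. Let $S$ denote Steiner symmetrization in the last coordinate, and let $c(y)$ be the height of the midpoint of the chord of $K$ over $y$. Given an admissible $\varphi$ on $SK$ with barycenter $(\bar y,\bar t)$, define $\varphi_\pm$ on $K$ by $\varphi_\pm(y,c(y)\pm t)=\varphi(y,t)$. Their barycenters are $(\bar y,\bar c\pm\bar t)$ for a common $\bar c$. So the chord of $M(K)$ over $\bar y$ has length at least $2|\bar t|$, which proves $M(SK)\subset S(M(K))$. Thus symmetrization does not increase $\vol(M(K))$. Since $M(K)$ depends continuously on $K$ and suitable symmetrals converge to a ball, the inequality follows.
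\end{proof}

\begin{lemma}\label{caps}
For $0<s\le0.98$,
\[
1-r(s)^2\le\bigl(2(d+1)s\bigr)^{2/(d+1)}\qquad\text{and}\qquad r(s)^2\ge c\min\left\{1,\frac{\ln(1/s)}d\right\}.
\]
\end{lemma}

\begin{proof}
The first inequality is trivial for $s>1/2$. Otherwise the cap is $B\cap\{x_1\ge t\}$ with $0\le t\le r(s)$, and
\[
s\kappa_d\ge\kappa_{d-1}\int_t^1x(1-x^2)^{(d-1)/2}\,dx=\frac{\kappa_{d-1}}{d+1}(1-t^2)^{(d+1)/2}.
\]
Now use $\kappa_d\le2\kappa_{d-1}$.

For the second inequality, the part of $B$ where $x_1^2+x_2^2\ge\rho^2$ has volume $(1-\rho^2)^{d/2}\kappa_d$. By rotational symmetry, at least a third of it lies in $\{x_1\ge\rho/2\}$. Hence $r(s)^2\ge\frac14(1-(3s)^{2/d})$ for $s\le1/4$, which suffices in that range. Finally, $r$ is decreasing and $sr(s)=(1-s)r(1-s)$. For $1/4<s\le0.98$ this gives $r(s)\ge r(0.02)/49\ge c/\sqrt d$.
\end{proof}

For the examples we need one more known estimate.

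\begin{theoremp}[Carl and Pajor \cite{CP}, Gluskin \cite{Glu}]
For $n\ge2d$ unit vectors $u_1,\ldots,u_n\in\R^d$, the set $\{x:|\langle u_j,x\rangle|\le1\text{ for all }j\}$ has volume at least $(c/\ln(n/d))^{d/2}$.
\end{theoremp}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{reduce} we may assume that the families are reduced. Write $\Lambda=\Lambda(n,d)$.

\medskip\noindent\textbf{The case $n\ge3d$.} Some colorful intersection is bounded. To see this, take outer normals $u_1,\ldots,u_d$ from the first $d$ colors. They are linearly independent. For small $t>0$, the point $p=-t(u_1+\cdots+u_d)$ lies in the convex hull of the outer normals of each color. B\'ar\'any's theorem gives normals $u_{d+1},\ldots,u_{2d}$ from the next $d$ colors with $p\in\conv\{0,u_{d+1},\ldots,u_{2d}\}$. Then only $x=0$ satisfies $\langle u_i,x\rangle\le0$ for all $i\le2d$.

Choose $H_i\in\ff_i$ so that $P=H_1\cap\cdots\cap H_n$ has the least possible volume. Then $1\le\vol(P)<\infty$. Put
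\[
\delta=\min\left\{0.36,\ \frac{2d}n,\ 32d(d+2)^2q^{(d+1)/2}\right\}.
\]
By Lemma~\ref{drop} there is $j$ with $\vol(P)\ge(1-\delta)\vol(P_j)$. For every $H\in\ff_j$ the intersection $P_j\cap H$ is colorful, so its volume is at least $\vol(P)$. Hence $\vol(P_j\setminus H)\le\delta\vol(P_j)$. Since $e\delta<0.98$, Lemma~\ref{float} gives
\[
\vol\left(\bigcap\ff_j\right)\ge r^d,\qquad\text{where }r=r(e\delta).
\]

We must check that $r^{-2}\le1+C\Lambda$. By the first part of Lemma~\ref{caps},
\[
1-r^2\le\bigl(64e\,d(d+1)(d+2)^2\bigr)^{2/(d+1)}q\le C_1q
\]
for an absolute constant $C_1$. If $q\le1/(2C_1)$, then $r^{-2}\le1+2C_1q\le1+2C_1\Lambda$.

Suppose instead that $q>1/(2C_1)$. From $e\delta\le\min\{0.98,2ed/n\}$ we get $\ln(1/(e\delta))\ge c\ln(n/d)$. Also $1-q\le\min\{1,\frac2{d-1}\ln(n/d)\}$. The second part of Lemma~\ref{caps} therefore gives $r^2\ge c(1-q)$, and so $r^{-2}\le(2C_1/c)\Lambda$.

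\medskip\noindent\textbf{The case $2d\le n<3d$.} Let $P$ be a colorful intersection of $3d$ half-spaces. By Helly's theorem, applied to their interiors, $P$ has non-empty interior. If $P$ is bounded, apply Lemma~\ref{drop}(a) $d$ times. This leaves $2d$ of the half-spaces, whose intersection has volume at most
\[
\vol(P)\prod_{m=2d+1}^{3d}\frac m{m-2d}=\binom{3d}d\vol(P)\le7^d\vol(P).
\]
Thus every colorful intersection of $3d$ half-spaces has volume at least $7^{-d}$. By the previous case, some color has an intersection of volume at least $\bigl(49(1+C\Lambda(3d,d))\bigr)^{-d/2}$. Since $\Lambda\ge\Lambda(3d,d)\ge1/8$, the factor $49$ can be absorbed in $C$.

\medskip\noindent\textbf{Optimality.} Let $P=\{x:\langle u_j,x\rangle\le1,\ j=1,\ldots,n\}$ with $|u_j|=1$, and write $\vol(P)=\rho^d\kappa_d$. We claim that $\rho^2\ge1+c\Lambda$.

The theorem of Carl, Pajor, and Gluskin, together with $\Lambda\le(d-1)/(2\ln(n/d))$, gives $\rho^2\ge c_1\Lambda$ for an absolute constant $c_1>0$. This proves the claim if $c_1\Lambda\ge2$.

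Otherwise $q=\Lambda/(1+\Lambda)\ge c\Lambda$. Define $t\in(0,1)$ by $1-t^2=n^{-2/(d-1)}$, so that $1-t^2\ge q/4$. A cap $\{u\in S^{d-1}:\langle u,u_j\rangle>t\}$ has no more area than a hemisphere with the same boundary. Its normalized measure is therefore at most $\frac12(1-t^2)^{(d-1)/2}=1/(2n)$. So the radial function $\rho_P$ of $P$, which is at least $1$ everywhere, is at least $1/t$ on half of the sphere. Integrating with the normalized measure,
\[
\rho^2=\left(\int\rho_P^d\right)^{2/d}\ge\int\rho_P^2\ge\frac12+\frac1{2t^2}\ge1+\frac q8.
\]
This proves the claim. Now take a family of half-spaces tangent to $B$ whose intersection has volume close enough to $\kappa_d$. After rescaling, it is the required example, with a smaller value of $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $n\ge(C'd/\ep)^{(d-1)/2}$ for a large absolute constant $C'$, then $n\ge3d$ and $\Lambda\le2q\le8\ep/(C'd)$. Hence $(1+C\Lambda)^{d/2}\le1+\ep$.

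Conversely, the facets of a small cube show that $n\ge2d$ is necessary. The examples in Theorem~\ref{main} then force $1+\ep\ge(1+c\Lambda)^{d/2}\ge1+cd\Lambda/2$, and $\Lambda\ge q\ge n^{-2/(d-1)}$.
\end{proof}

\section{Quantitative Helly theorems with $2d$ sets or colors}\label{sec-twod}

This section uses a different method. As in \cite{Nas}, we choose $d$ half-spaces that form a cone and $d$ more that confine it to a simplex. We choose the cone by averaging over facets. This gives a second, short proof of the optimal monochromatic bound, with an explicit constant. It also works with exactly $2d$ colors.

\begin{theorem}[Quantitative Helly with $2d$ sets]\label{mono}
If any $2d$ or fewer members of a family $\ff$ of convex sets in $\R^d$ have an intersection of volume at least one, then
\[
\vol\left(\bigcap\ff\right)\ge\frac{\kappa_d}{(4e^2)^d}.
\]
\end{theorem}

\begin{theorem}[Quantitative Helly with $2d$ colors]\label{twod}
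Let $\ff_1,\ldots,\ff_{2d}$ be families of convex sets in $\R^d$ such that every colorful choice of $2d$ sets has an intersection of volume at least one. Then, for some $i$,
\[
\vol\left(\bigcap\ff_i\right)\ge\frac{\kappa_d}{(e^2(d+1))^d}\ge(Cd)^{-3d/2}.
\]
\end{theorem}

Let $K$ be a full-dimensional polytope. For each facet $F$, consider the affine function whose value at $x\in K$ is $\vol(\conv(\{x\}\cup F))/\vol(K)$. Let $\cg(K)$ be the set of these functions. The sets $\{f\ge0\}$ with $f\in\cg(K)$ are the facet half-spaces of $K$, and
\begin{equation}\label{unity}
\sum_{f\in\cg(K)}f\equiv1,\qquad\text{so that}\qquad\sum_{f\in\cg(K)}\nabla f=0.
\end{equation}
Write $D(f_1,\ldots,f_d)=|\det(\nabla f_1,\ldots,\nabla f_d)|$. If this number is non-zero and $\omega_1,\ldots,\omega_d>0$, then
\begin{equation}\label{simplex}
\vol\left\{x:f_1(x),\ldots,f_d(x)\ge0,\ \sum_i\frac{f_i(x)}{\omega_i}\le d\right\}=\frac{d^d}{d!}\cdot\frac{\omega_1\cdots\omega_d}{D(f_1,\ldots,f_d)}.
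\end{equation}

The next lemma is a standard lower bound for mixed volumes of projection bodies; compare \cite{GP}.

\begin{lemma}\label{dets}
If $K_1,\ldots,K_d$ are full-dimensional polytopes of volume at most $V$, then
\[
\sum_{f_1\in\cg(K_1),\ldots,f_d\in\cg(K_d)}D(f_1,\ldots,f_d)\ge\frac{d!\,\kappa_d}{d^d\,V}.
\]
\end{lemma}

\begin{proof}
The sum is $d!$ times the mixed volume of the zonotopes $\sum_{f\in\cg(K_i)}[0,\nabla f]$. By the Aleksandrov--Fenchel inequality, a mixed volume is at least the geometric mean of the volumes. So we may assume that all $K_i$ equal one polytope $K$.

Let $u$ be the unit normal of a facet chosen with probability proportional to its area, and let $u_1,\ldots,u_d$ be independent copies of $u$. If $S$ is the surface area of $K$, the sum equals
\[
\left(\frac S{d\vol(K)}\right)^d\,\mathbb E\,|\det(u_1,\ldots,u_d)|.
\]
The sum is invariant under volume-preserving affine maps. By Petty's theorem \cite{Pet}, one such map makes $\mathbb E\,uu^T=I/d$. Then Hadamard's inequality and the Cauchy--Binet formula give $\mathbb E|\det|\ge\mathbb E\det^2=d!/d^d$. By the isoperimetric inequality, the first factor is at least $\kappa_d/\vol(K)$.
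\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
The proof of Lemma~\ref{reduce}, applied to a single family, lets us assume that $\ff$ consists of the facet half-spaces of a full-dimensional polytope $K$.

Let $f_1,\ldots,f_d\in\cg(K)$, and let $G=f_1\cdots f_d$ attain its maximum on $K$ at $x_0$. Since $G^{1/d}$ is concave and non-negative on $K$, we have $G\ge t^dG(x_0)$ on $tx_0+(1-t)K$ for $0\le t\le1$. Hence
\[
\frac1{\vol(K)}\int_KG\ge G(x_0)\int_0^1d\,t^{d-1}(1-t)^d\,dt=\frac{G(x_0)}{\binom{2d}d}\ge\frac{G(x_0)}{4^d}.
\]
By \eqref{unity}, the left-hand sides add up to $1$ over all $d$-tuples. Comparing with Lemma~\ref{dets}, we find a tuple with $D(f_1,\ldots,f_d)>0$ and
\[
\frac{G(x_0)}{D(f_1,\ldots,f_d)}\le4^d\,\frac{d^d\vol(K)}{d!\,\kappa_d}.
\]
Put $\omega_i=f_i(x_0)>0$. As $x_0$ maximizes $\sum_i\ln f_i$, the affine function $g=\sum_if_i/\omega_i$ is at most $d$ on $K$. By linear programming duality, $g\le d$ already holds on the intersection of some $d$ facet half-spaces. Together with the half-spaces $\{f_i\ge0\}$, these have their intersection inside the simplex in \eqref{simplex}. Since $d^d/d!\le e^d$, we get $1\le(4e^2)^d\vol(K)/\kappa_d$.
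\end{proof}

For the colorful theorem we need a replacement for the duality step. Assume that $\ff_1,\ldots,\ff_{2d}$ are reduced, and write $\cg_i=\cg(K_i)$. Let $J$ be a set of $d$ colors. For a choice $\sigma=(f_j)_{j\in J}$ with $f_j\in\cg_j$, we use the following notation:
\begin{itemize}
\item $P_\sigma=\bigcap_{j\in J}\{f_j\ge0\}$ is a simplicial cone, and $x_\sigma$ is its apex;
\item $Q_\sigma$ is the convex cone generated by the vectors $-\nabla f_j$.
\end{itemize}
An affine function with gradient in $Q_\sigma$ attains its maximum over $P_\sigma$ at $x_\sigma$. Call $\theta\in\R^d$ \emph{generic for $J$} if it lies in no hyperplane spanned by $d-1$ gradients from the colors in $J$. For such $\theta$ put
\[
m_J(\theta)=\sum_{\sigma:\,\theta\in Q_\sigma}D(\sigma),\qquad p_J(\theta)=\sum_{\sigma:\,\theta\in Q_\sigma}D(\sigma)\,x_\sigma.
\]

The first assertion of the next lemma is Ivanov's balanced conic covering lemma \cite{Iva}. He also uses facet areas as weights, and an affine version of that lemma to handle translations. Our estimate comes from the convexity in the second assertion and from the choice of $J$.

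\begin{lemma}\label{walls}
The function $m_J(\theta)$ is a positive constant $m_J$. The function $\langle\theta,p_J(\theta)\rangle$ extends to a convex, positively homogeneous function $h_J$ on $\R^d$.
\end{lemma}

\begin{proof}
Both $m_J$ and $p_J$ are constant on the chambers of the arrangement of hyperplanes above. Let $\theta$ cross one hyperplane $W$, at a point on no other, towards the side of the unit normal $\nu$. By general position, $W$ contains exactly $d-1$ gradients. Nothing changes unless they have distinct colors and the crossing point is a positive combination of their negatives.

In that case let $j\in J$ be the missing color. The cones affected are those obtained by completing these $d-1$ functions with some $f\in\cg_j$. The vector $\theta$ enters $Q_\sigma$ if $\langle\nabla f,\nu\rangle<0$, and leaves it if $\langle\nabla f,\nu\rangle>0$. The $d-1$ functions vanish together on a line $y+\R\nu$, and
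\[
D(\sigma)=\alpha\,|\langle\nabla f,\nu\rangle|,\qquad x_\sigma=y-\frac{f(y)}{\langle\nabla f,\nu\rangle}\,\nu,
\]
where $\alpha>0$ does not depend on $f$. By \eqref{unity}, the jumps of $m_J$ and $p_J$ are
\[
-\alpha\sum_{f\in\cg_j}\langle\nabla f,\nu\rangle=0\qquad\text{and}\qquad-\alpha\sum_{f\in\cg_j}\langle\nabla f,\nu\rangle\,x_\sigma=\alpha\nu.
\]
So $m_J$ is constant. It is positive because each $Q_\sigma$ has non-empty interior.

The linear functions $\langle\,\cdot\,,p_J\rangle$ of adjacent chambers agree on their common wall, so they define a continuous function $h_J$. Along a line that crosses the hyperplanes one at a time, the slope of $h_J$ never decreases. By continuity, $h_J$ is convex.
\end{proof}

For an affine function $g$ define
\[
\omega_J(g)=g(0)+\frac{h_J(\nabla g)}{m_J}.
\]
By Lemma~\ref{walls}, $\omega_J$ is subadditive and positively homogeneous. If $\nabla g$ is generic, then $\omega_J(g)$ is a weighted average of the numbers $g(x_\sigma)=\max_{P_\sigma}g$ over those $\sigma$ with $\nabla g\in Q_\sigma$. There are finitely many cones $Q_\sigma$ and they are closed. Passing to a limit, we see that
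\begin{equation}\label{close}
\text{for every affine $g$ there is $\sigma$ with }\max_{P_\sigma}g\le\omega_J(g).
\end{equation}

\begin{lemma}\label{circuits}
Let $i\notin J$ and $I=J\cup\{i\}$. Then
\[
m_J\sum_{f\in\cg_i}\omega_J(f)=\sum_{l\in I}m_{I\setminus\{l\}}.
\]
\end{lemma}

\begin{proof}
Call a choice $(f_l)_{l\in I}$ \emph{positive} if its gradients have a linear dependence with positive coefficients. Let $\sigma_l$ be the choice with $f_l$ omitted. For each $l$, the vector $\nabla f_l$ is generic for $I\setminus\{l\}$, and the choice is positive exactly when $\nabla f_l\in Q_{\sigma_l}$.

For a positive choice, Cramer's rule shows that $\sum_lD(\sigma_l)f_l$ is a constant function. Evaluating it at $x_{\sigma_i}$ and at $0$ gives
\[
D(\sigma_i)f_i(x_{\sigma_i})=\sum_{l\in I}D(\sigma_l)f_l(0).
\]
Add these identities over all positive choices. The left side becomes $m_J\sum_{f\in\cg_i}\omega_J(f)$. The $l$-th term on the right becomes $m_{I\setminus\{l\}}\sum_{f\in\cg_l}f(0)$, which is $m_{I\setminus\{l\}}$ by \eqref{unity}.
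\end{proof}

\begin{proof}[Proof of Theorem \ref{twod}]
By Lemma~\ref{reduce} we may assume that the families are reduced. Let $V=\max_i\vol(K_i)$. Choose a set $J$ of $d$ colors for which $m_J$ is largest. Number the other colors $1,\ldots,d$, and write $\omega=\omega_J$.

Let $i\le d$ and $f\in\cg_i$. By hypothesis, each $P_\sigma\cap\{f\ge0\}$ has positive volume. Hence $\max_{P_\sigma}f>0$ for all $\sigma$, and \eqref{close} gives $\omega(f)>0$. By Lemma~\ref{circuits} and the choice of $J$,
\[
\sum_{f\in\cg_i}\omega(f)\le d+1.
\]
The products $\omega(f_1)\cdots\omega(f_d)$ with $f_i\in\cg_i$ therefore add up to at most $(d+1)^d$. Comparing with Lemma~\ref{dets}, we find a choice with
\[
\frac{\omega(f_1)\cdots\omega(f_d)}{D(f_1,\ldots,f_d)}\le(d+1)^d\,\frac{d^d\,V}{d!\,\kappa_d}.
\]
The function $g=\sum_if_i/\omega(f_i)$ satisfies $\omega(g)\le d$ by subadditivity. By \eqref{close}, there is a choice $\sigma$ from the colors in $J$ with $g\le d$ on $P_\sigma$. The colorful intersection $P_\sigma\cap\{f_1\ge0\}\cap\cdots\cap\{f_d\ge0\}$ lies in the simplex in \eqref{simplex}. Hence $1\le(e^2(d+1))^dV/\kappa_d$.
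\end{proof}

\noindent\textbf{Remark.} The proof of Theorem~\ref{main} needs \eqref{gamma} to force $\delta_0<1/e$. Since $\gamma(1/e)=(e-1)^{-2}$, this requires more than $(e-1)^2d\approx2.95d$ colors. The proof of Theorem~\ref{twod} works with $2d$ colors, but it pays the factor $(d+1)^d$ where the monochromatic proof pays $4^d$. We have not been able to close this gap, and we leave the following statement open.

\begin{conjecture}
The conclusion of Theorem~\ref{twod} holds with the bound $(Cd)^{-d/2}$.
\end{conjecture}

\end{document}
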